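\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,mathtools,geometry,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Lb}{\mathbb{L}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\db}{\bar\partial}
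\newcommand{\sm}{\mathrm{sm}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Der}{\mathrm{Der}}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\Dol}{\mathrm{Dol}}
\newcommand{\cCx}{\mathrm{cCx}}
\newcommand{\cCxi}{\mathrm{cCx}_\infty}
\newcommand{\dAn}{\mathsf{dAn}}
\newcommand{\dCx}{\mathsf{dCx}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The Newlander--Nirenberg theorem for derived manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Newlander--Nirenberg theorem identifies complex manifolds with smooth manifolds carrying an integrable almost complex structure. Bellier-Millès and Yalin asked for a homotopy coherent version of this description in derived geometry, and studied its formal counterpart by means of curved operads.

In this article, we prove such a theorem. The $\infty$-category of derived smooth spaces with an integrable almost complex structure is equivalent to the $\infty$-category of derived complex analytic spaces. The data are only assumed to be $C^\infty$, and there is no restriction on the singularities or on the amplitude of the cotangent complex. The main analytic step is an $L^2$ estimate for nonlinear superconnections on complex hyperbolic space.

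We deduce a Newlander--Nirenberg theorem for singular complex spaces. We also show that the André--Quillen complex of a $\cCxi$-structure with smooth coefficients is the structure sheaf of a derived analytic space.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{Motivations and antecedents}

A complex manifold can be given by its sheaf of holomorphic functions, or by a splitting of the complexified cotangent bundle of a smooth manifold such that $\db^2=0$. The two descriptions agree by the theorem of Newlander and Nirenberg \cite{NN57}. The first one has been extended to derived geometry by Lurie, Porta and Pridham \cite{DAG,Por15,Pri20}.

Whether the second one also extends is a question of Bellier-Millès and Yalin, see \cite{Yal21} and the introduction of \cite{BMY24}. Bellier-Millès showed in \cite{BM18} that formal complex structures are homotopy algebras over a real operad. In \cite{BMY24}, the curved version of these algebras, the $\cCxi$-algebras, is proposed as the local picture of an integrable structure on a derived space. Their André--Quillen complexes are related there to Pridham's dg algebras with entire functional calculus (EFC-dgas). These results concern formal power series. The global definition and the integrability theorem are left open.

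Passing from formal to smooth coefficients is a problem of analysis. A derived manifold is locally the derived zero locus of smooth equations on $\Rb^m$, and any closed subset of $\Rb^m$ is such a locus. A homotopy coherent complex structure provides an almost complex structure on $\Rb^m$, but its Nijenhuis tensor is only known to vanish along this closed set. The classical theorem therefore does not apply. An integrability theorem has to show, among other things, that the closed set is complex analytic.

\subsection*{Integrability in the derived context}

We work with \emph{derived smooth spaces}, which are locally dg manifolds with finitely many generators in each negative degree. They include the derived manifolds of \cite{BLX20,Car23}, for which the total number of generators is finite. The larger class is needed to accommodate all singular complex spaces.

An \emph{integrable almost complex structure} on such a space $X$ consists of a splitting
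\[
\Lb_X\otimes\Cb\simeq \Lb^{0,1}\oplus\overline{\Lb^{0,1}}
\]
of the cotangent complex, together with a homotopy coherent Dolbeault differential on the algebra $\Ac=\Sym(\Lb^{0,1}[-1])$. See Definition \ref{def: structure}. In the language of Toën and Vezzosi \cite{TV20}, on which this definition is modelled, it is a complex derived foliation complementary to its conjugate. On a manifold, it is an integrable almost complex structure in the usual sense. The \emph{holomorphic functions} $\Hol(\Ac)$ are given by the total complex of $\Ac$, truncated in degrees $\leq0$.

\begin{thm}[Theorem \ref{thm: main}]
The functor $(X,\Ac)\mapsto(X,\Hol(\Ac))$ is an equivalence from the $\infty$-category of derived smooth spaces with an integrable almost complex structure to the $\infty$-category of derived complex analytic spaces. It preserves the underlying derived smooth space.
\end{thm}

For example, a smooth map germ of rank zero is contact equivalent to a holomorphic germ if and only if its derived zero locus admits an integrable almost complex structure (Corollary \ref{cor: Kuranishi}).

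The proof has three steps. We first reduce $\Ac$ to an algebra of finite rank in each degree. This reduction is only valid modulo functions which are flat along the zero locus, so it produces a curved algebra, and we remove the curvature by an explicit formula. We then construct holomorphic coordinates. Besides an almost complex structure, the differential contains higher homotopies, which are themselves first order differential operators. The main observation is that they are bounded for the complex hyperbolic metric of the ball, so that an $L^2$ estimate absorbs them. Finally, an adjunction turns the local statement into an equivalence of $\infty$-categories.

\subsection*{Singular complex spaces}

The local analysis has a consequence whose statement involves no homotopy theory.

\begin{thm}[Theorem \ref{thm: singular}]
Let $J$ be a germ of smooth almost complex structure at $0\in\Rb^{2n}$. Let $I$ be a proper ideal of the ring $E$ of germs of smooth complex functions. The following conditions are equivalent.
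\begin{itemize}
\item[(1)] We have $\db_JI\subset I\Omega^{0,1}$ and $\db_J^{\,2}E\subset I\Omega^{0,2}$, and $E/I$ has a resolution by free $E$-modules of finite rank.
\item[(2)] There are smooth complex coordinates $w_1,\dots,w_n$ such that $\db_Jw_k\in I\Omega^{0,1}$ and $I$ is generated by holomorphic functions of $w$.
\end{itemize}
\end{thm}

The case $I=0$ is the Newlander--Nirenberg theorem. When $J$ is integrable and the resolution has finite length, this is a theorem of Pali \cite{Pal03}.

\subsection*{$\cCxi$-structures with smooth coefficients}

The equations defining a $\cCxi$-algebra still make sense when power series are replaced by smooth functions. We obtain the following local answer to the question in its operadic form.

\begin{thm}[Theorem \ref{thm: cCx}]
The André--Quillen complex of a smooth $\cCxi$-structure is the structure sheaf of a derived analytic space, whose underlying derived smooth space is the given one. Locally, every derived analytic space arises in this way.
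\end{thm}

\subsection*{Other integrability theorems}

The closest earlier results are linear. On a manifold which is already complex, flat $\db$-connections were integrated by Koszul and Malgrange for vector bundles \cite{KM58} and by Pali for sheaves \cite{Pal03}. Block did the same for flat superconnections \cite{Blo10}, and Zeng studies the extension to transversely holomorphic foliations \cite{Zen26}. Nonlinear theorems are known for supermanifolds \cite{McH89} and, to infinite order along the strata, for manifolds with generalized corners \cite{AJ26}. In all these situations the Nijenhuis tensor of the underlying manifold vanishes identically.

Our methods have several sources. The use of $L^2$ estimates to prove the Newlander--Nirenberg theorem is due to Kohn and Hörmander \cite{Koh63,Hor90}. Complete metrics are used as by Andreotti and Vesentini \cite{AV65}, and potentials with bounded gradient as by Donnelly and Fefferman \cite{DF83}. Proposition \ref{prop: generators} and Lemma \ref{lem: transfer} adapt arguments of \cite{KM58,Blo10} from modules to algebras. Dolbeault algebras modulo flat functions appear in the work of Yu on formal neighbourhoods of submanifolds \cite{Yu12}.

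\section*{Notations and conventions}

Gradings are cohomological, and $\tau$ is the good truncation in degrees $\leq 0$. We write $B_\Cb=B\otimes_\Rb\Cb$. The sheaves of smooth real, smooth complex and holomorphic functions on $U$ are $C^\infty_U$, $\Ec_U$ and $\Oc_U$. A \emph{negative family} $\xi$ is a family of generators of negative degrees, with finitely many in each degree. The free graded commutative $S$-algebra on $\xi$ is $S[\xi]$.

A \emph{dg $C^\infty$-ring} is a real cdga in degrees $\leq0$ whose degree $0$ part carries compatible operations for all smooth functions on the spaces $\Rb^m$. An \emph{EFC-dga} is defined likewise over $\Cb$, with entire functions. In both cases the operations descend to the quotient by any ideal. Both categories have model structures in which weak equivalences are quasi-isomorphisms and fibrations are surjective in negative degrees \cite{CR12,Pri20}. \emph{All derivations are required to satisfy the chain rule on smooth functions.} The cotangent complex $\Lb_B$ of a dg $C^\infty$-ring refers to such derivations.

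For an algebra $A=\bigoplus_{p\geq0}A_p$ with an additional \emph{weight} grading, we put $|A|=\prod_pA_p$ and filter it by weight. This filtration is complete, so a filtered map which is a quasi-isomorphism on the associated graded is a quasi-isomorphism. If $A_0=B_\Cb$ for a dg $C^\infty$-ring $B$, entire functions act on $|A|^0$ by Taylor's formula
\begin{equation}\label{eq: Taylor}
h(a)=\sum_\alpha\frac{1}{\alpha!}\,(\partial^\alpha h)(a_0)\,(a-a_0)^\alpha ,
\end{equation}
where $a_0$ is the weight $0$ part of the tuple $a$. The same formula applies to holomorphic germs when $a_0$ is a tuple of smooth germs.

Sheaves of $C^\infty_U$-modules are soft, and their stalks are localisations of their global sections. Hence a map of complexes of such modules is a quasi-isomorphism on stalks if and only if it is one on sections over every open set.

\section{Complex structures on derived smooth spaces}

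In this section, we define the two $\infty$-categories to be compared and we construct an adjunction on the level of algebras.

\subsection{Charts and spaces}

\begin{defn}
\begin{itemize}
\item A \emph{smooth chart} is an open set $U\subset\Rb^m$ with a sheaf of cdgas $\Bc=(C^\infty_U[\xi],\delta)$, where $\xi$ is a negative family.
\item A \emph{holomorphic chart} is an open set $U\subset\Cb^n$ with a sheaf of cdgas $\Rc=(\Oc_U[\zeta],\delta)$, where $\zeta$ is a negative family.
\item The \emph{zero locus} $Z\subset U$ of a chart is the support of its sheaf $H^0$.
\item A \emph{derived smooth space} is a topological space with a hypersheaf of dg $C^\infty$-rings, locally equivalent to $(Z,\Bc|_Z)$ for a smooth chart.
\item A \emph{derived analytic space} is a topological space with a hypersheaf of EFC-dgas, locally equivalent to $(Z,\Rc|_Z)$ for a holomorphic chart.
\end{itemize}
Hypersheaves take values in the $\infty$-categories presented by the model categories. A morphism is a continuous map $f$ together with a map $f^{-1}\Oc_Y\to\Oc_X$. We denote by $\dAn$ the $\infty$-category of derived analytic spaces.
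\end{defn}

Holomorphic charts are produced by Tate's process of killing cohomology classes.

\begin{lem}\label{lem: Tate}
Let $\Cc$ be a sheaf of $\Oc$-cdgas near a closed polydisc $K$, whose terms have no higher cohomology on $K$. Assume that the sheaves $H^j(\Cc)$ are coherent, that they vanish for $j>0$, and that $\Oc\to H^0(\Cc)$ is onto. Then there is a quasi-isomorphism of $\Oc$-algebras from a holomorphic chart to $\Cc$ on the interior of $K$.
\end{lem}

\begin{proof}
We start with $\Rc_{(0)}=\Oc$. Suppose that $\Rc_{(k)}\to\Cc$ is defined near $K$ and that its cone has no cohomology in degrees $\geq-k$. By Cartan's Theorems A and B, the cohomology of the cone in degree $-k-1$ is generated by finitely many cocycles $(r,c)$ defined near $K$. For each of them we adjoin a generator $\zeta$ of degree $-k-1$, with $\delta\zeta=r$ and $\zeta\mapsto c$. This defines $\Rc_{(k+1)}$, and we take the union.
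\end{proof}

\begin{rem}
In particular, every complex space belongs to $\dAn$. By the lemma and the comparison of \cite[Section 4]{Pri20}, the objects of $\dAn$ are the derived analytic spaces of \cite{DAG,Por15} whose truncation is an ordinary complex space. We do not use this comparison.
\end{rem}

Let $S$ be the stalk at a point of one of the dg algebras in this article, and assume that evaluation at this point is a dg map. We denote by $\mf$ its kernel and by $TS=\mf/\mf^2$ the \emph{linearisation} of $S$. This complex has a basis formed by the coordinates and the generators.

\begin{lem}\label{lem: inverse}
Let $\psi:B'\to B$ be a morphism between stalks of smooth charts at points of their zero loci. If $\psi$ is bijective in degree $0$ and $T\psi$ is a quasi-isomorphism, then $\psi$ is a quasi-isomorphism.
\end{lem}

\begin{proof}
The map $T\psi$ is also a quasi-isomorphism modulo the degree $0$ parts. Nakayama's lemma gives $B^{-1}=\psi(B'^{-1})+\delta B^{-2}$, so $H^0(\psi)$ is bijective. The relative cotangent complex of $\psi$ is semi-free on a negative family, and its fibre at the point is acyclic. It therefore vanishes, again by Nakayama's lemma. A map of connective cdgas with these two properties is a quasi-isomorphism \cite[Corollary 7.4.3.4]{HA}.
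\end{proof}

The functor $B\mapsto B_\Cb$ from dg $C^\infty$-rings to EFC-dgas is right Quillen. On a cell algebra, its left adjoint replaces each generator $y$ by two generators $\re y$ and $\im y$. We denote the \emph{derived} left adjoint by $R\mapsto R^{\sm}$. It gives the underlying derived smooth space of a derived analytic space.

\begin{lem}\label{lem: sm}
If $R=\Oc_x[\zeta]$ for a negative family $\zeta$, then $R^\sm\simeq C^\infty_x[\re\zeta,\im\zeta]$.
\end{lem}

\begin{proof}
The disc embeds as a closed submanifold of $\Cb^2$ \cite{Ale77}, and every curve in $\Cb^2$ has a reduced global equation. A polydisc $\Delta\subset\Cb^n$ is thus the transverse zero locus of $n$ entire functions on $\Cb^{2n}$. Their Koszul algebra is a cofibrant resolution of $\Oc(\Delta)$, by Theorem B. The Koszul algebra of their real and imaginary parts resolves $C^\infty(\Delta)$. Hence $\Oc(\Delta)^\sm\simeq C^\infty(\Delta)$, and $\Oc_x^\sm\simeq C^\infty_x$ by a filtered colimit.

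In general, we take a cofibrant resolution $P\twoheadrightarrow\Oc_x$ and lift the cocycles $\delta\zeta$ successively. This gives a cofibrant resolution $P[\zeta]\to R$. The map $P^\sm[\re\zeta,\im\zeta]\to C^\infty_x[\re\zeta,\im\zeta]$ is the base change of a quasi-isomorphism along a semi-free extension, so it is a quasi-isomorphism.
\end{proof}

\subsection{Dolbeault algebras}

\begin{defn}
A \emph{mixed algebra} consists of a dg $C^\infty$-ring $B$, a weight graded complex cdga $(A,\delta)$ with $A_0=B_\Cb$, and a derivation $\epsilon$ of $A$ of degree $1$ and weight $1$ such that $(\delta+\epsilon)^2=0$. A morphism of mixed algebras is a \emph{weak equivalence} if it is a quasi-isomorphism for $\delta$ in each weight.
\end{defn}

Mixed algebras form a model category (Proposition \ref{prop: model}). The derivation $\epsilon$ induces a map $\Lb_B\otimes\Cb\to A_1[1]$, called the \emph{anchor}. Its source is self-conjugate, so it also maps to the conjugate module $\overline{A_1}[1]$.

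\begin{defn}\label{def: structure}
A mixed algebra is a \emph{Dolbeault algebra} if the following maps are equivalences:
\begin{itemize}
\item[(D1)] the anchor together with its conjugate, $\Lb_B\otimes\Cb\to A_1[1]\oplus\overline{A_1}[1]$;
\item[(D2)] the products $\Sym^p_{A_0}(A_1)\to A_p$, where the symmetric powers are derived.
\end{itemize}
An \emph{integrable almost complex structure} on a derived smooth space $(X,\Bc)$ is a hypersheaf of mixed algebras $(\Bc,\Ac)$ whose stalks are Dolbeault algebras. With morphisms defined as above, these objects form an $\infty$-category $\dCx$.
\end{defn}

\begin{example}\label{ex: standard}
\begin{enumerate}
\item On a manifold, (D1) says that $A_1[1]$ is the module of $(0,1)$-forms of an almost complex structure $J$. Then (D2) gives $A=\Omega^{0,\bullet}$, and the existence of $\epsilon$ is the condition $\db_J^{\,2}=0$.
\item Let $\Rc=\Oc_U[\zeta]$ be a holomorphic chart and let $\Bc=C^\infty_U[\re\zeta,\im\zeta]$. The quotient of the de Rham algebra of $\Bc_\Cb$ by the forms $dz$ and $d\zeta$ is a sheaf of Dolbeault algebras
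\[
\Omega^{0,\bullet}_\Rc=\Bc_\Cb[d\bar z,d\bar\zeta].
\]
The same construction applies to any cell EFC-dga.
\end{enumerate}
\end{example}

\begin{lem}\label{lem: weight zero}
A morphism of Dolbeault algebras which is a quasi-isomorphism in weight $0$ is a weak equivalence.
\end{lem}

\begin{proof}
By (D1), the direct sum of its weight $1$ part with the conjugate map is a quasi-isomorphism. So the weight $1$ part is one, and we conclude by (D2).
\end{proof}

\subsection{Holomorphic functions}

For a mixed algebra $A$, we put
\[
\Hol(A)\coloneqq\tau(|A|,\delta+\epsilon).
\]
By the chain rule, the operations \eqref{eq: Taylor} preserve cocycles. Thus $\Hol(A)$ is an EFC-dga.

\begin{prop}\label{prop: adjunction}
The functor $\Hol$ is right Quillen and preserves weak equivalences. Its derived left adjoint $\Dol$ takes values in Dolbeault algebras, and the dg $C^\infty$-ring underlying $\Dol(R)$ is naturally $R^\sm$.
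\end{prop}

\begin{proof}
The functor $\Hol$ is accessible and it preserves limits, fibrations and weak equivalences. This proves the first assertion. The functor $(B,A)\mapsto B$ is left adjoint to the functor which places $B$ in weight $0$, and the composite of the latter with $\Hol$ is $B\mapsto B_\Cb$. This proves the last assertion.

Let $P$ be a cell EFC-dga with generators $y$. A morphism $P\to\Hol(A)$ is a choice of elements $\sum_py_p\in|A|$ such that
\[
\delta y_p+\epsilon y_{p-1}=(\delta_Py)_p .
\]
So $\Dol(P)$ is freely generated by $\re y_0$, $\im y_0$, the $y_p$ for $p\geq1$, and their images under $\epsilon$. The right hand side above is an expression in the elements $y'_q$ alone. For $p\geq1$ we may therefore replace the generator $\epsilon y_{p-1}$ by $\delta y_p$. This identifies $(\Dol(P),\delta)$ with
\[
\Omega^{0,\bullet}_P\otimes\Cb[y_p,\delta y_p;\ p\geq1].
\]
The quotient by the elements $y_p$ and $\epsilon y_{p-1}$, for $p\geq 1$, is then a weak equivalence of mixed algebras $\Dol(P)\to\Omega^{0,\bullet}_P$.
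\end{proof}

\section{Nonlinear superconnections}

This section contains the analysis. We fix a neighbourhood $U$ of $0\in\Cb^n$, generators $\theta_1,\dots,\theta_n$ of degree $1$, and a negative family $\zeta$. We put
\[
\Cc=\Ec_U[\zeta,\theta].
\]
Each $\Cc^j$ is free of finite rank over $\Ec_U$. An element $c$ of degree $0$ is the sum of a function $c^\circ$, its \emph{scalar part}, and of a nilpotent element of the ideal $(\theta)$. So \eqref{eq: Taylor} applies to $\Cc^0$. By a \emph{change of generators} we mean an isomorphism of graded algebras over a local diffeomorphism which preserves $(\theta)$, acts on scalar parts by pullback, and commutes with \eqref{eq: Taylor}.

\begin{defn}
A \emph{flat superconnection} on $\Cc$ is a derivation $Q$ of degree $1$ such that $Q^2=0$, $Q\bar z_j=\theta_j$, and the coefficient of $\theta_j$ in $Qz_k$ vanishes at $0$ for all $j$ and $k$.
\end{defn}

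We identify $\theta_j$ with $d\bar z_j$ and write $\partial_k=\partial/\partial z_k$. Then
\begin{equation}\label{eq: Q}
Q=\db+\sum_k\mu_k\partial_k+V,\qquad \mu_k=Qz_k,\qquad V=\sum_a(Q\zeta_a)\frac{\partial}{\partial\zeta_a}.
\end{equation}
Let $\mu_k'=\sum_j\mu_{kj}\theta_j$ be the part of $\mu_k$ which is linear in $\theta$. For degree reasons, every other term of $\mu_k$ has at least two factors $\theta$. Near $0$, the vector fields $\partial/\partial\bar z_j+\sum_k\mu_{kj}\partial_k$ span the $(0,1)$-bundle of an almost complex structure $J$. It need not be integrable.

\begin{thm}\label{thm: coordinates}
Let $Q$ be a flat superconnection. After a change of generators near $0$, we have $Qz_k=0$ and $Q\bar z_k=\theta_k$ for all $k$. The same holds if $Q$ is only given on the stalk $\Cc_0$.
\end{thm}

The construction only uses $Q$ in degrees $\geq-1$, where finitely many coefficients occur. The statement for stalks therefore needs no separate argument.

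\subsection{Normalisation on the ball}

\begin{lem}\label{lem: Gray}
There are changes of generators, depending on $t>0$, which turn $Q$ into operators $Q^t$ of the form \eqref{eq: Q} on the closed unit ball, with the following properties.
\begin{enumerate}
\item The coefficients of $Q^t$ are smooth for $0\leq t\leq t_0$ and $|z|\leq1$, and $Q^0=\db$.
\item The form $\nu=\sum_k\bar z_k\mu_k'$ associated with $Q^t$ vanishes on the vectors of standard type $(0,1)$ which are tangent to the unit sphere $S$.
\end{enumerate}
\end{lem}

\begin{proof}
We substitute $t^2z$, $t^2\theta$ and $t^{\deg\zeta_a}\zeta_a$ for $z$, $\theta$ and $\zeta_a$. A monomial of degree $j$ with $q$ factors $\theta$ is multiplied by $t^{q+j}$. In the new generators, the terms with $q$ factors $\theta$ thus acquire the factor $t^{q-1}$ in $Qz_k$ and the factor $t^{q+1}$ in $Q\zeta_a$. Their coefficients are evaluated at $t^2z$. Since $\mu_{kj}(0)=0$, this gives (1).

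Let $J^t$ be the corresponding almost complex structures and let $\Hc^t=TS\cap J^tTS$. For small $t$, this is a smooth family of contact structures on $S$. By Gray's stability theorem \cite[Theorem 2.2.2]{Gei08}, there is a smooth isotopy $\phi_t$ of $S$ with $\phi_0=\mathrm{id}$ which carries $\Hc^0$ to $\Hc^t$. We extend it to an isotopy of the closed ball which is the identity near $0$. We take $z'=\phi_t^{-1}$ as new coordinates and $\theta'=Q^t\bar z'$ as new generators. Property (1) is preserved, and now $J^t\Hc^0=\Hc^0$.

The $(0,1)$-vectors of $J^t$ are the vectors $v+\sum_k\mu_k'(v)\partial_k$, with $v$ of standard type $(0,1)$. Those which lie in $\Hc^0\otimes\Cb$ form a space of dimension $n-1$. For such a vector, both summands are tangent to $S$. By dimension, every $v$ tangent to $S$ occurs, and the tangency of the second summand reads $\nu(v)=0$.
\end{proof}

\subsection{An estimate on complex hyperbolic space}

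Let $\varrho=1-|z|^2$. We endow the open ball with the complete Kähler metric $\omega=-i\partial\db\log\varrho$, with its Levi-Civita connection $\nabla$, and with the finite measure $\varrho^{n+2}\omega^n$. A section of $\Cc^j$ is a finite family of $(0,q)$-forms indexed by monomials in $\zeta$, and we declare these monomials orthonormal. Pointwise norms $|\cdot|$, $L^2$ norms $\|\cdot\|$ and formal adjoints refer to these choices. Constants $c$ are independent of $t$.

\begin{lem}\label{lem: bounded}
Let $P=Q^t-\db$. In degrees $0$ and $1$, the principal symbol of $P$ is bounded by $ct$. Every smooth section $u$ of $\Cc^1$ satisfies
\[
|Pu|+|P^*u|\leq ct\,(|u|+|\nabla u|).
\]
\end{lem}

\begin{proof}
We say that a tensor $\Xi$ has \emph{order} $a$ if $|\Xi|+|\nabla\Xi|=O(\varrho^a)$. Orders add under tensor products. The form $\alpha=-\partial\varrho/\varrho$ is bounded. For a vector field $X$ of type $(1,0)$, we have
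\[
|X|^2=\varrho^{-1}|X|^2_{\mathrm{eucl}}+|\alpha(X)|^2,\qquad
\nabla_YX=\nabla^{\mathrm{eucl}}_YX+\alpha(Y)X+\alpha(X)Y^{1,0}.
\]
Dually, $\nabla\theta_j=-\bar\alpha\otimes\theta_j-\theta_j\otimes\bar\alpha$. Put $N=\sum_kz_k\partial_k$ and $X_k=\partial_k-\bar z_kN$, so that $\alpha(X_k)=\bar z_k$. Smooth functions on the closed ball have order $0$, and the formulas above give the following orders:
\[
\begin{array}{c|cccc}
\text{tensor}&\varrho,\ \db\varrho&\theta_j&X_k&\partial_k,\ N\\ \hline
\text{order}&1&1/2&-1/2&-1
\end{array}
\]

We claim that the tensor $\mu=\sum_k\mu_k\otimes\partial_k$ has order $0$. For the terms with at least two factors $\theta$, this is immediate from the table. For the remaining terms, we write
\[
\sum_k\mu'_k\otimes\partial_k=\sum_k\mu_k'\otimes X_k+\nu\otimes N,\qquad
\nu=\sum_j\nu(\bar X_j)\theta_j-\nu(\bar N)\db\varrho .
\]
The functions $\nu(\bar X_j)$ vanish on $S$ by Lemma \ref{lem: Gray}, so they are smoothly divisible by $\varrho$. We obtain a combination of the tensors $\theta_j\otimes X_k$, $\varrho\,\theta_j\otimes N$ and $\db\varrho\otimes N$, which have nonnegative order. This proves the claim. All the coefficients are smooth in $(t,z)$ and vanish at $t=0$, so in fact $|\mu|+|\nabla\mu|\leq ct$.

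Since $\nabla_{\partial_k}\theta_j=0$, the operator $\sum_k\mu_k\partial_k$ is the contraction of $\mu$ with $\nabla$. The operator $V$ is linear over $\Ec_U[\theta]$. It is thus a matrix of exterior products with forms whose coefficients are $O(t)$, and its norm is $O(t)$. This bounds $P$. Its adjoint also involves $\nabla\mu$ and the bounded form $d\log\varrho$, so it satisfies the same bound.
\end{proof}

\begin{prop}\label{prop: L2}
Let $t$ be small. For every $g\in L^2(\Cc^1)$ with $Q^tg=0$, there exists $u\in L^2(\Cc^0)$ such that $Q^tu=g$, $(Q^t)^*u=0$ and $\|u\|\leq c\|g\|$.
\end{prop}

\begin{proof}
The Ricci form is $-(n+1)\omega$, and the weight $\varrho^{n+2}$ has curvature $(n+2)\omega$. For a compactly supported $(0,q)$-form $v$, the Bochner--Kodaira formula \cite[Section 1]{Siu82} reads
\[
\|\db v\|^2+\|\db^*v\|^2=\|\nabla^{0,1}v\|^2+q\|v\|^2 .
\]
The curvature tensor and $d\log\varrho$ are bounded. An integration by parts therefore gives $\|\nabla^{1,0}v\|\leq c(\|\nabla^{0,1}v\|+\|v\|)$. All the components of a section of $\Cc^1$ have $q\geq1$, because the $\zeta$ have negative degrees. So every compactly supported smooth section $v$ of $\Cc^1$ satisfies
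\[
\|v\|+\|\nabla v\|\leq c\,(\|\db v\|+\|\db^*v\|).
\]
For small $t$, Lemma \ref{lem: bounded} allows us to absorb $P$ and $P^*$, which gives
\begin{equation}\label{eq: estimate}
\|v\|\leq c\,(\|Q^tv\|+\|(Q^t)^*v\|).
\end{equation}

The metric is complete, so there are exhausting cut-off functions whose differentials tend uniformly to $0$. The symbols of $Q^t$ and $(Q^t)^*$ are bounded. By cutting off and applying Friedrichs' lemma, as in \cite[Section 5.2]{Hor90}, the estimate \eqref{eq: estimate} extends to all $v\in L^2$ such that $Q^tv$ and $(Q^t)^*v$ are in $L^2$.

The maximal closed extensions of $Q^t$ in degrees $0$ and $1$ compose to zero. By \eqref{eq: estimate} and \cite[Lemma 4.1.1]{Hor90}, the range of the first is the kernel of the second, and the solution $u$ of minimal norm satisfies $\|u\|\leq c\|g\|$. This solution is orthogonal to the images of compactly supported sections of $\Cc^{-1}$. Hence $(Q^t)^*u=0$.
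\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: coordinates}]
We apply Proposition \ref{prop: L2} to $g=Q^tz_k$, which is $O(t)$ with all its derivatives. We get solutions $u_k$ with $\|u_k\|=O(t)$. The operator $(Q^t,(Q^t)^*)$ on $\Cc^0$ depends smoothly on $t$ and equals $(\db,\db^*)$ for $t=0$. For small $t$, its symbol is therefore uniformly injective on $|z|\leq1/2$. By elliptic regularity, $u_k$ is smooth near $0$ and is $O(t)$ in the $C^1$ norm.

We fix a small $t$ and put $w_k=z_k-u_k+u_k^\circ(0)$. These elements are closed, and their scalar parts are coordinates near $0$. We define an algebra morphism $\Psi$ by $\Psi(\zeta)=\zeta$, $\Psi(\theta_j)=Q^t\overline{w_j^\circ}$ and, for a smooth function $\varphi$,
\[
\Psi(\varphi)=\sum_\beta\frac1{\beta!}\,(\partial_z^\beta\varphi)(w^\circ)\,(w-w^\circ)^\beta .
\]
Near $0$, it is bijective on the associated graded of the finite $(\theta)$-adic filtration. So it is a change of generators. The chain rule gives
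\[
Q^t\Psi(\varphi)=\sum_k\Psi(\partial_k\varphi)\,Q^tw_k+\Psi(\db\varphi)=\Psi(\db\varphi).
\]
Thus $\Psi^{-1}Q^t\Psi$ has the required form.
\end{proof}

\subsection{Holomorphic generators}

\begin{prop}\label{prop: generators}
Let $Q$ be a flat superconnection with $Qz_k=0$ for all $k$.
\begin{enumerate}
\item At every point $x$, the free generators $\zeta$ of $\Cc_x$ over $\Ec_x[\theta]$ can be chosen so that $Q\zeta\in R\coloneqq\Oc_x[\zeta]$. The inclusion $R\to\Cc_x$ is then a quasi-isomorphism. This only requires $Q$ to be given on $\Cc_x$.
\item The $\Oc_U$-modules $H^j(\Cc)$ are coherent, they vanish for $j>0$, and $\Oc_U\to H^0(\Cc)$ is onto.
\end{enumerate}
\end{prop}

\begin{proof}
Let $E_j\subset\Ec_x$ be the ring of germs which are holomorphic in $z_1,\dots,z_j$. Assume by induction that $Q\zeta\in E_{j-1}[\zeta,\theta_j,\dots,\theta_n]$. On $\Lambda=E_{j-1}[\zeta,\theta_{j+1},\dots,\theta_n]$, we write $Q=Q'+\theta_jL$, where $Q'$ and $L$ are derivations of $\Lambda$. They commute because $Q^2=0$.

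In each degree, $\Lambda$ is free of finite rank over $E_{j-1}$, and $L=\partial/\partial\bar z_j+W$ for a matrix $W$. The equation $\partial G/\partial\bar z_j=-WG$ has a solution with entries in $E_{j-1}$ and $G(x)=1$. Indeed, on a small disc in the variable $z_j$, an invertible solution is given by the Neumann series of the Cauchy transform, and this series preserves smooth and holomorphic dependence on the other variables \cite{KM58}.

Hence each $\zeta_a$ is the value at $x$ of an element $\zeta_a'\in\Lambda$ with $L\zeta'_a=0$. The substitution $\zeta\mapsto\zeta'$ is the identity at $x$, so it is bijective in each degree. In the new generators we have $L=\partial/\partial\bar z_j$. Therefore $Q\zeta'=Q'\zeta'$ lies in $\ker L=E_j[\zeta',\theta_{j+1},\dots,\theta_n]$, which completes the induction. After $n$ steps, $\Cc_x$ is the total Dolbeault complex of $R$, and (1) follows from the Dolbeault lemma.

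In degrees $\geq j-1$, this identification involves finitely many germs. It therefore holds on a neighbourhood of $x$, which may depend on $j$. On this neighbourhood, $H^j(\Cc)$ is the cohomology in degree $j$ of a complex of free $\Oc$-modules of finite rank, which ends with $\Oc$ in degree $0$. This proves (2).
\end{proof}

\section{Local integrability}

In this section, we reduce an arbitrary integrable structure on a chart to a flat superconnection. It is convenient to allow differentials with components of every weight.

\begin{defn}
A \emph{Dolbeault structure} on a smooth chart $(U,\Bc)$ is a sheaf of weight graded algebras $\Ac$ on $U$ with $\Ac_0=\Bc_\Cb$, endowed with derivations $Q_k$ of degree $1$ and weight $k\geq0$, such that:
\begin{itemize}
\item $Q_0$ extends $\delta$, and $Q=\sum_kQ_k$ has square zero on $|\Ac|$;
\item (D1) and (D2) hold on stalks, with $Q_0$ and $Q_1$ in place of $\delta$ and $\epsilon$.
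\end{itemize}
\end{defn}

\begin{thm}\label{thm: local}
Let $\Ac$ be a Dolbeault structure on a smooth chart $(U,\Bc)$ with zero locus $Z$, and let $\Oc_Z=\tau|\Ac|\big|_Z$.
\begin{enumerate}
\item The complex $|\Ac|$ has no cohomology sheaves in positive degrees, and $(Z,\Oc_Z)$ is a derived analytic space.
\item For every $x\in Z$, the projection to weight $0$ induces an equivalence $\Oc_{Z,x}^\sm\to\Bc_x$.
\end{enumerate}
\end{thm}

The cohomology of $|\Ac|$ is supported exactly on $Z$. Indeed, every $\Bc$-module is acyclic outside $Z$, while at a point of $Z$ the ring $H^0(|\Ac|)$ maps to the nonzero ring $H^0(\Bc_\Cb)$. We work near a point of $Z$, which we take as the origin.

\subsection{Small models}

\begin{lem}\label{lem: transfer}
Let $E$ be the ring of smooth complex functions on an open subset of $\Rb^m$, or of their germs at a point. Let $A$ be a weight graded $E$-algebra with derivations $Q_k$ of degree $1$ and weight $k$, such that $Q=\sum_kQ_k$ has square zero and $Q_0$ is $E$-linear. Let $\varphi:(G,\delta)\to(A,Q_0)$ be a quasi-isomorphism of weight graded $E$-cdgas, with $G$ semi-free over $E$.

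Then there are a differential $Q'=\delta+Q_1'+Q'_2+\cdots$ and a filtered morphism of cdgas $\Phi:(|G|,Q')\to(|A|,Q)$ whose associated graded is $\varphi$. The morphism $\Phi$ commutes with \eqref{eq: Taylor}.
\end{lem}

\begin{proof}
We define $Q'$ and $\Phi$ on the coordinates $x$ and on the generators, one weight at a time. On functions, we put $\Phi(h)=\sum_\alpha\partial^\alpha h\cdot(\Phi(x)-x)^\alpha/\alpha!$, which ensures the last assertion.

Assume that $a=Q'^2$ and $b=Q\Phi-\Phi Q'$ raise the weight by at least $k\geq1$. Their weight $k$ components are derivations $a_k:G\to G$ and $b_k:G\to A$. The identities $[Q',a]=0$ and $Qb+bQ'=-\Phi a$ give
\[
[\delta,a_k]=0,\qquad Q_0b_k+b_k\delta=-\varphi a_k .
\]
So $(a_k,b_k)$ is a cocycle in the cone of $\Der(G,G)\to\Der(G,A)$. This cone is acyclic, since the module of differentials of $G$ is semi-free. Adding terms $Q'_k$ and $\Phi_k$ of weight $k$ changes the cocycle by the coboundary
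\[
\bigl([\delta,Q_k'],\ Q_0\Phi_k-\Phi_k\delta-\varphi Q_k'\bigr).
\]
We can thus make it vanish and continue.
\end{proof}

\begin{lem}\label{lem: small}
To prove Theorem \ref{thm: local} at the origin, we may assume that $U\subset\Cb^n$, that $\Ac=\Sym_{\Bc_\Cb}(M)$ for a semi-free module $M$, and that
\begin{equation}\label{eq: small}
|\Ac|=\Ec_U[[\eta]][\sigma,\zeta,\theta],\qquad Q\bar z_j=\theta_j,\qquad Q\sigma_i=f_i+\eta_i .
\end{equation}
Here $\theta_1,\dots,\theta_n$ and $\eta_1,\dots,\eta_r$ have weight $1$ and degrees $1$ and $0$ respectively, $\sigma_1,\dots,\sigma_r$ have weight $0$ and degree $-1$, the family $\zeta$ is negative, and $f_i\in\Ec(U)$. We may assume moreover that:
\begin{enumerate}
\item the functions $f_i$ vanish to second order at $0$;
\item the coefficient of the monomial $\theta_j$ in $Qz_k$ vanishes at $0$;
\item for $1\leq a\leq r$, we have $Q\zeta_a\equiv\bar f_a+\sum_ic_{ai}\eta_i$ modulo $(\theta)+(\eta)^2$, where the functions $c_{ai}$ vanish at $0$.
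\end{enumerate}
\end{lem}

\begin{proof}
We shrink $U$ finitely many times, keeping it a ball.

Suppose that $\delta\xi$ has a nonzero linear part at $0$, for a generator $\xi$ of degree $-1$ or $-2$. We take $\delta\xi$ as a coordinate or as a generator, and we divide by $(\xi,\delta\xi)$. After finitely many steps we obtain a surjective quasi-isomorphism $\Bc(U)\to\Bc'(U')$. Its target is cofibrant, so it has a section. The section is given by a retraction $\pi:U\to U'$ and a quasi-isomorphism $\Bc'\to\pi_*\Bc$. We replace $\Ac$ by $\pi_*\Ac$, and then its weight $0$ part by $\Bc'_\Cb$. Along $Z$, these are graded quasi-isomorphisms. We may therefore assume that $T=T\Bc_0$ satisfies $H^jT=T^j$ for $j=0,-1$.

By (D1), $\Ac_1(U)$ is a homotopy retract of a semi-free module with generators in degrees $\leq1$, finitely many in each degree. It thus has a resolution $M$ of the same kind \cite[Proposition 7.2.4.11]{HA}. Let $TM$ be the fibre of $M$ at $0$. Cancelling pairs of generators as above, we arrange that $H^j(TM)=(TM)^j$ for $j=1,0$. By (D2), the map $\Sym(M)\to\Ac$ is a quasi-isomorphism in each weight. Lemma \ref{lem: transfer} allows us to replace $\Ac$ by $\Sym(M)$. The anchor is unchanged up to homotopy.

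By (D1), the anchor $H(T_\Cb)\to H(TM)[1]$ is onto, and its kernel $W$ satisfies
\begin{equation}\label{eq: W}
H(T_\Cb)=W\oplus\overline W .
\end{equation}
We choose linear complex coordinates $z_k$ forming a basis of $W^0$. We choose constant linear combinations $\zeta_1,\dots,\zeta_r$ of the generators forming a basis of $W^{-1}$. We put $\sigma_i=\bar\zeta_i$ and $f_i=\delta\sigma_i$, so that $\delta\zeta_i=\bar f_i$.

The elements $Q_1\bar z_j$ and $Q_1\sigma_i$ give bases of $(TM)^1$ and $(TM)^0$. Near $0$, a filtered automorphism therefore replaces the generators of $M$ of degrees $1$ and $0$ by $\theta_j=Q\bar z_j$ and $\eta_i=Q\sigma_i-f_i$. The remaining generators of $\Bc_\Cb$ and $M$ have negative degrees, and we add them to the family $\zeta$. In a given degree there are finitely many monomials in $\sigma,\zeta,\theta$, so completion only affects the variables $\eta$. This gives \eqref{eq: small}. Property (1) says that $H^0T=T^0$. Properties (2) and (3) say that $z_k$ and $\zeta_a$ belong to $W$.
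\end{proof}

\subsection{Elimination of the formal variables}

We would like to divide by the elements $\sigma_i$ and $Q\sigma_i$. This amounts to substituting $-f$ for $\eta$ in a formal series, which only makes sense modulo flat functions.

Let $I$ be the ideal generated by the $f_i$ and $\bar f_i$. Let $\nf\subset\Ec_U$ be the ideal of functions all of whose derivatives are locally $O(|f|^k)$ for every $k$. It is stable under differentiation. We denote by $\hat\Ec$ the presheaf $\Ec_U/\nf$.

\begin{lem}\label{lem: flat}
\begin{enumerate}
\item A smooth function $h$ with $|h|\geq c|f|^2$, for some $c>0$, acts bijectively on $\nf$.
\item On every open set, $\hat\Ec=\lim_k\Ec_U/I^k$.
\item Let $K$ be a dg module over a cdga, and let $e$ be an element of degree $-1$ of this cdga. If $Qe$ acts bijectively on $K$, then $K$ is acyclic.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $u\in\nf$, all the derivatives of $u/h$ are $O(|f|^k)$ on the set where $f\neq0$. Since $f$ is locally Lipschitz, the extension of $u/h$ by zero is smooth and lies in $\nf$. Injectivity holds because the elements of $\nf$ vanish where $f=0$.

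(2) It is clear that $\bigcap_kI^k\subset\nf$, and (1) with $h=|f|^2$ gives the reverse inclusion. An element of the limit is represented by a series $\sum a_{\alpha\beta}f^\alpha\bar f^\beta$. By Borel's lemma, there is a smooth function $F(z,s)$ with Taylor series $\sum a_{\alpha\beta}(z)s^\alpha\bar s^\beta$ along $s=0$. Then $F(z,f(z))$ is a preimage.

(3) A cocycle of $K$ can be written $(Qe)k$, where $k$ is a cocycle. It is then equal to $Q(ek)$.
\end{proof}

Let $\Cc=\Ec_U[\zeta,\theta]$, which is a graded subalgebra of $|\Ac|$, and let $\hat\Cc=\hat\Ec[\zeta,\theta]$.

\begin{lem}\label{lem: elimination}
For any Dolbeault structure of the form \eqref{eq: small}, the substitution $\sigma=0$, $\eta=-f$ defines a surjection $\pi:|\Ac|\to\hat\Cc$. The differential descends to $\hat\Cc$, and $\pi$ is a quasi-isomorphism on every open set.
\end{lem}

\begin{proof}
The series with coefficients in $\nf$ form a dg ideal of $|\Ac|$. For $e=\sum_i\bar f_i\sigma_i$, the element $Qe$ is the sum of $|f|^2$ and of terms of positive weight. It acts bijectively on this ideal, by Lemma \ref{lem: flat} (1) and a geometric series. So the ideal is acyclic.

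Put $\eta'=Q\sigma=f+\eta$. By Lemma \ref{lem: flat} (2), the quotient by this ideal is
\[
\hat\Ec[[\eta]][\sigma,\zeta,\theta]=\hat\Ec[[\eta']][\sigma,\zeta,\theta].
\]
It is complete for the dg ideal $\mathfrak j=(\sigma,\eta')$, and its quotient by $\mathfrak j$ is $\hat\Cc$. The complex $\mathfrak j^k/\mathfrak j^{k+1}$ is the tensor product of $\hat\Cc$ with the $k$-th symmetric power of the acyclic complex spanned by $\sigma$ and $\eta'$. It is acyclic for $k\geq1$, so $\mathfrak j$ is acyclic.
\end{proof}

\subsection{Removing the curvature}

A lift to $\Cc$ of the differential of $\hat\Cc$ has no reason to square to zero. Its curvature can however be removed.

\begin{lem}\label{lem: curvature}
In the situation of Lemma \ref{lem: small}, there is a flat superconnection on $\Cc$ near $0$ for which $\Cc\to\hat\Cc$ is a quasi-isomorphism on every open set.
\end{lem}

\begin{proof}
Lifting its values on $z$ and $\zeta$, we lift the differential of $\hat\Cc$ to a derivation $d$ of $\Cc$ with $d\bar z=\theta$ and $d\theta=0$. Its curvature $\Theta=d^2$ is a derivation with values in $\nf\Cc$. It commutes with $d$ and vanishes on $\bar z$ and $\theta$.

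For $a\leq r$, let $s_a$ be the scalar part of $d\zeta_a$. By Lemma \ref{lem: small} (3), we have $s_a\equiv\bar f_a-\sum_ic_{ai}f_i$ modulo $I^2$. Hence $|s|\geq|f|/2$ near $0$. We put $e_0=\sum_{a\leq r}\bar s_a\zeta_a$. The element $de_0$ is the sum of $|s|^2$ and of a nilpotent element. So it acts bijectively on $\nf\Cc$, and it is invertible where $f\neq0$. With $e=e_0/de_0$, the formula
\[
Q_\Cc\coloneqq d-e\,\Theta
\]
thus defines a derivation of $\Cc$ with smooth coefficients. It agrees with $d$ modulo $\nf$, and $Q_\Cc\bar z=\theta$.

On the set where $f\neq0$, we have $e^2=0$ and
\[
de=1+(de_0)^{-2}e_0\,\Theta(e_0)=1+e\,\Theta(e).
\]
It follows that
\[
Q_\Cc^2=\bigl(1-de+e\,\Theta(e)\bigr)\Theta=0
\]
on this set. Since $Q_\Cc^2$ takes values in $\nf\Cc$, it vanishes everywhere. By Lemma \ref{lem: small} (2), $Q_\Cc$ is a flat superconnection. Finally, the scalar part of $Q_\Cc e_0$ is still $|s|^2$, so $\nf\Cc$ is acyclic by Lemma \ref{lem: flat}.
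\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: local}]
Near $0$, the previous lemmas provide surjective quasi-isomorphisms
\[
|\Ac|\xrightarrow{\ \pi\ }\hat\Cc\longleftarrow\Cc .
\]
The second map is the restriction of $\pi$ to a subalgebra which is stable under \eqref{eq: Taylor}. Both maps therefore induce the same entire functional calculus on $\hat\Cc^0$, and their truncations are morphisms of EFC-dgas. By Theorem \ref{thm: coordinates}, Proposition \ref{prop: generators} (2) and Lemma \ref{lem: Tate}, the algebra $\Cc$ receives a quasi-isomorphism from a holomorphic chart near $0$. This proves (1).

Let $R=\Cb\{w\}[\zeta']\to\Cc_0$ be the quasi-isomorphism of Proposition \ref{prop: generators} (1), where $w$ denotes the closed coordinates. We lift the composite $R\to\hat\Cc_0$ through the surjective quasi-isomorphism $\pi$. To do so, we lift the $w_k$ to cocycles, extend to $\Cb\{w\}$ by \eqref{eq: Taylor}, and lift the generators $\zeta'$ successively. We get a quasi-isomorphism of EFC-dgas $R\to\Oc_{Z,0}$. By Lemma \ref{lem: sm}, the map in (2) is represented by the induced morphism
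\begin{equation}\label{eq: psi}
\psi:C^\infty_0[\re\zeta',\im\zeta']\longrightarrow\Bc_0 .
\end{equation}
We have $\psi(w_k)\equiv w_k^\circ$ modulo $I$, and $I\subset\mf^2$. So $\psi$ is bijective in degree $0$.

We now compare linearisations at $0$. The map $TR\to T\Cc$ is injective, with acyclic cokernel spanned by $\bar w$ and $Q_\Cc\bar w$. We have $T\Cc=T\hat\Cc$ because $\nf\subset\mf^2$. The map $T\pi$ is onto, with acyclic kernel spanned by $\sigma$ and $\eta$. Hence $TR\to T|\Ac|$ is a quasi-isomorphism. In the exact sequence
\[
0\to TM\to T|\Ac|\to T_\Cb\to0,
\]
the connecting map is the anchor, which is onto. So $H(TR)$ maps isomorphically onto $W$. The complexified linearisation of the source of $\psi$ is $TR\oplus\overline{TR}$. By \eqref{eq: W}, $T\psi$ is a quasi-isomorphism, and Lemma \ref{lem: inverse} gives (2).
\end{proof}

\section{The derived Newlander--Nirenberg theorem}

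In this section, we pass from charts to spaces and from objects to morphisms.

The functor $\Hol$ preserves homotopy limits, so it acts on hypersheaves by acting on their sections. Its left adjoint on hypersheaves is $\Dol$ followed by hypersheafification, and we still denote it by $\Dol$. Since $\Hol$ commutes with direct images, $\Dol$ commutes with inverse images, and in particular with stalks.

\begin{thm}\label{thm: main}
The functors $\Dol$ and $\Hol$ induce mutually inverse equivalences of $\infty$-categories
\[
\Dol:\dAn\rightleftarrows\dCx:\Hol .
\]
The derived smooth space underlying $\Dol(X,\Oc_X)$ is $(X,\Oc_X^\sm)$.
\end{thm}

We first prove the Dolbeault lemma for holomorphic charts.

\begin{lem}\label{lem: Dolbeault}
For a holomorphic chart $\Rc=\Oc_U[\zeta]$, the inclusion $\Rc\to|\Omega^{0,\bullet}_\Rc|$ is a quasi-isomorphism on stalks.
\end{lem}

\begin{proof}
Let $\zeta_1,\dots,\zeta_r$ be the generators of degree $-1$. The algebra has the form \eqref{eq: small}, with $\theta=d\bar z$, $\sigma_i=\bar\zeta_i$, $\eta_i=d\bar\zeta_i$ and $f_i=\delta\bar\zeta_i$. For the other generators $\zeta_b$, we replace $d\bar\zeta_b$ by $Q\bar\zeta_b$. Lemma \ref{lem: elimination} then gives a quasi-isomorphism
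\[
|\Omega^{0,\bullet}_\Rc|\to\hat\Ec[\zeta,\theta]\otimes\Cb[\bar\zeta_b,Q\bar\zeta_b].
\]
The second factor is quasi-isomorphic to $\Cb$, and the differential of the first one is $\db+\delta$. The map from $\Rc$ to the first factor is the composite
\[
\Rc\to\Ec_U[\zeta,\theta]\to\hat\Ec[\zeta,\theta].
\]
The first arrow is a quasi-isomorphism by the classical Dolbeault lemma. The kernel of the second is acyclic, by Lemma \ref{lem: flat} applied to $e=\sum_if_i\zeta_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $\Rc$ be a holomorphic chart. By Lemma \ref{lem: Dolbeault} and Proposition \ref{prop: strict} (1), the map $\Rc|_Z\to\Hol(\Omega^{0,\bullet}_\Rc|_Z)$ is an equivalence. Its adjoint $\Dol(\Rc|_Z)\to\Omega^{0,\bullet}_\Rc|_Z$ is an equivalence in weight $0$ by Lemma \ref{lem: sm}. It is then an equivalence by Proposition \ref{prop: adjunction} and Lemma \ref{lem: weight zero}. Therefore $\Dol$ sends $\dAn$ to $\dCx$, and the unit of the adjunction is an equivalence on $\dAn$.

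Let now $(X,\Bc,\Ac)$ be an object of $\dCx$. By Proposition \ref{prop: strict} (2), it is locally given by a Dolbeault structure on a smooth chart. Theorem \ref{thm: local} (1) shows that $(X,\Hol(\Ac))$ belongs to $\dAn$. Theorem \ref{thm: local} (2) says that the counit $\Dol(\Hol(\Ac))\to\Ac$ is an equivalence in weight $0$ on every stalk. It is thus an equivalence by Lemma \ref{lem: weight zero}, and $\Dol$ is essentially surjective.

Finally, let $X$ and $Y$ be derived analytic spaces and let $f:X\to Y$ be a continuous map. We have
\[
\mathrm{Map}(f^{-1}\Dol(\Oc_Y),\Dol(\Oc_X))\simeq\mathrm{Map}(f^{-1}\Oc_Y,\Hol(\Dol(\Oc_X)))\simeq\mathrm{Map}(f^{-1}\Oc_Y,\Oc_X).
\]
Taking the disjoint union over all $f$, we see that $\Dol$ is fully faithful. The last assertion is part of Proposition \ref{prop: adjunction}.
\end{proof}

For a Kuranishi chart, the result takes a concrete form.

\begin{cor}\label{cor: Kuranishi}
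Let $s:(\Rb^m,0)\to(\Rb^l,0)$ be a smooth germ with $ds(0)=0$. Its derived zero locus admits an integrable almost complex structure near $0$ if and only if $m=2n$, $l=2r$ and
\[
g\cdot s=h\circ w
\]
for a smooth germ $g$ with values in $\mathrm{GL}_l(\Rb)$, a germ of diffeomorphism $w:(\Rb^m,0)\to(\Cb^n,0)$ and a holomorphic germ $h:(\Cb^n,0)\to(\Cb^r,0)$.
\end{cor}

\begin{proof}
The derived zero locus is the chart $\Bc=C^\infty_U[\xi_1,\dots,\xi_l]$ with $\delta\xi=s$. The condition is sufficient by Example \ref{ex: standard} (2). Conversely, the proof of Lemma \ref{lem: small} does not modify this chart, so we have the morphism $\psi$ of \eqref{eq: psi}. We choose $r$ elements $\zeta'_a\in R^{-1}$ whose images form a basis of $W^{-1}$. By \eqref{eq: W}, the real and imaginary parts of the $\psi(\zeta_a')$ form a basis $g\cdot\xi$ of $\Bc_0^{-1}$. Applying $\delta$ gives the formula, with $h_a=\delta\zeta_a'$.
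\end{proof}

\section{Singular spaces and $\cCxi$-structures}

\subsection{Integrability modulo an ideal}

Let $J$ be a germ of smooth almost complex structure at $0\in\Rb^{2n}$ and let $E=\Ec_0$. We denote by $\Omega^{0,\bullet}$ the algebra of germs of $(0,\bullet)$-forms for $J$, and by $\db_J$ the component of bidegree $(0,1)$ of $d$.

\begin{thm}\label{thm: singular}
For a proper ideal $I\subset E$, the following conditions are equivalent.
\begin{enumerate}
\item We have $\db_JI\subset I\Omega^{0,1}$ and $\db_J^{\,2}E\subset I\Omega^{0,2}$, and $E/I$ has a possibly infinite resolution by free $E$-modules of finite rank.
\item There are smooth complex coordinates $w_1,\dots,w_n$ such that $\db_Jw_k\in I\Omega^{0,1}$ and $I$ is generated by holomorphic functions of $w$.
\end{enumerate}
\end{thm}

\begin{proof}
Assume (1). The derivation $\db_J$ descends to $A=\Omega^{0,\bullet}/I\Omega^{0,\bullet}$. Its square vanishes on functions $u$ and on the forms $\db_Ju$, which together generate $A$. So it is a differential.

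Tate's process gives a resolution $(E[\zeta],\delta)\to E/I$ by a negative family. Indeed, at each stage the cone is quasi-isomorphic to a bounded above complex of free modules of finite rank, so its top cohomology is finitely generated. Let $z$ be complex linear coordinates for $J(0)$. Sending $\theta_j$ to $\db_J\bar z_j$, we get a map $E[\zeta,\theta]\to A$. It is a quasi-isomorphism in each weight, when $\theta$ has weight $1$, $\delta\theta=0$ and $Q_0=0$ on $A$.

Lemma \ref{lem: transfer} provides a differential $Q$ on $C=E[\zeta,\theta]$ and a dg map $\Phi:C\to(A,\db_J)$. For degree reasons, $\Phi$ is the original map, and it kills $\zeta$. Hence $Q\bar z_j\equiv\theta_j$ modulo $(I,\zeta)$, and we may replace $\theta_j$ by $Q\bar z_j$. Since $\db_Jz_k$ vanishes at $0$, the differential $Q$ is then a flat superconnection on the stalk $C$. It satisfies $H^0(C/(\theta))=E/I$.

We apply Theorem \ref{thm: coordinates} and Proposition \ref{prop: generators} (1). Let $w_k$ be the scalar parts of the closed coordinates. Applying $\Phi$ to these cocycles gives $\db_Jw_k\in I\Omega^{0,1}$. In the new generators, the differential of $C/(\theta)$ has holomorphic coefficients in $w$. Its image in degree $0$ is $I$, which proves (2).

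Assume (2). The chain rule gives $\db_JI\subset I\Omega^{0,1}$, and therefore $\db_J^{\,2}w_k\in I\Omega^{0,2}$. The form $\db_J^{\,2}u$ depends $E$-linearly on $\partial_Ju$, through the Nijenhuis tensor, and the $\partial_Jw_k$ form a basis of the $(1,0)$-forms. So $\db_J^{\,2}E\subset I\Omega^{0,2}$. Finally, $E$ is flat over the Noetherian ring $\Cb\{w\}$ by a theorem of Malgrange \cite[Chapter VI]{Mal66}. This provides the resolution.
\end{proof}

\begin{rem}
The resolution exists when $I$ is generated by a regular sequence. Some finiteness condition is necessary, as is shown by the ideal of germs which are flat at $0$, for the standard structure $J$. We do not know whether it is enough to assume that $I$ is finitely generated.
\end{rem}

\subsection{Smooth $\cCxi$-structures}

Let $U\subset\Rb^m$ be open, let $\xi$ be a negative family and let $\Bc=C^\infty_U[\xi]$. For each coordinate or generator $y$, we adjoin generators $D^ky$ of degree $\deg y+k$, for $k\geq1$. We give $D^ky$ \emph{length} $k$ and weight $1$, and we denote by $\Fc$ the completion of the resulting algebra for the length. It carries a continuous derivation $D$ of degree $1$, defined by $D(D^ky)=D^{k+1}y$ for $k\geq0$.

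\begin{defn}
A \emph{smooth $\cCxi$-structure} on $\Bc$ is a continuous real derivation $q$ of $\Fc$ of degree $1$ such that
\[
qD+Dq=0\qquad\text{and}\qquad q^2=D^2 .
\]
Its \emph{André--Quillen complex} is the cdga $(\Fc_\Cb,q+iD)$.
\end{defn}

With formal power series in place of smooth functions, and up to sign conventions, $(\Fc,D,q)$ is the dual of the bar construction of a $\cCxi$-algebra, and $q+iD$ is the André--Quillen differential with coefficients in $\Cb$ \cite[Sections 2.3 and 5]{BMY24}. This explains the terminology. The proof below only uses the definition.

The derivation $q$ lowers neither the length nor the weight, since $qD^ky=\pm D^kqy$. Its weight $0$ part restricts to a differential $\delta$ on $\Bc$, which is thus a smooth chart. Let $Z$ be its zero locus.

\begin{thm}\label{thm: cCx}
\begin{enumerate}
\item The André--Quillen complex of a smooth $\cCxi$-structure has no cohomology sheaves in positive degrees. The pair $(Z,\tau\Fc_\Cb|_Z)$ is a derived analytic space, with underlying derived smooth space $(Z,\Bc|_Z)$.
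\item Every derived analytic space is locally of this form.
\end{enumerate}
\end{thm}

\begin{proof}
(1) By Theorem \ref{thm: local}, it is enough to check (D1) and (D2). Subscripts denote weight components. Let $M_\pm$ be the module $\Fc_1\otimes\Cb$ with differential $q_0\pm iD_0$. The weight $1$ part of the complex is $M_+$, and its conjugate is $M_-$.

The operator $D_0$ is $\Bc$-linear and injective on $\Fc_1$. Its cokernel is free on the elements $Dy$, and is identified with $\Lb_\Bc[-1]$. Let $\pi$ be the projection to this cokernel. We consider the chain map
\[
\pi':M_+\oplus M_-\to\Lb_\Bc[-1]\otimes\Cb,\qquad(m,m')\mapsto\pi(m-m').
\]
The map in (D1) sends $dy$ to $(q_1y+iDy,\,q_1y-iDy)$. Its composite with $\pi'$ is the multiplication by $2i$. The kernel of $\pi'$ consists of the pairs $(u+D_0v,\,u-D_0v)$, and in these coordinates its differential is
\[
(u,v)\mapsto(q_0u+iD_0^2v,\ iu-q_0v).
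\]
The map $(u,v)\mapsto(-iv,0)$ is a continuous $\Bc$-linear contracting homotopy. So the map in (D1) is a continuous homotopy equivalence.

In characteristic $0$, ordinary and completed symmetric powers preserve such equivalences, and they agree on the semi-free module $\Lb_\Bc[-1]\otimes\Cb$. The map from the derived to the completed $p$-th symmetric power is therefore an equivalence for $M_+\oplus M_-$. It is then one for the summand $M_+$, which is (D2).

(2) Let $\Rc=\Oc_U[\zeta]$ be a holomorphic chart and let $\Bc=C^\infty_U[\re\zeta,\im\zeta]$. For $y$ among the $z_k$ and $\zeta_a$, we put
\[
qy=\delta y-iDy,\qquad q\bar y=\delta\bar y+iD\bar y,
\]
and we extend $q$ by $qD=-Dq$. Since $\delta y$ is holomorphic, we have $q\delta y=-iD\delta y$. Hence $q^2y=-iD\delta y+iDqy=D^2y$, and $q$ is a smooth $\cCxi$-structure. We have $(q+iD)y=\delta y$, so $\Rc\to\tau\Fc_\Cb$ is a morphism of EFC-dgas. By (1), it becomes an equivalence along $Z$ after applying $(-)^\sm$. It is then an equivalence by Lemma \ref{lem: weight zero} and Theorem \ref{thm: main}.
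\end{proof}

\appendix

\section{Model category structure and strict models}

In this appendix, we prove the two homotopical facts about mixed algebras which are used above.

\begin{prop}\label{prop: model}
Mixed algebras form a combinatorial model category, in which the fibrations are the maps which are surjective in positive weights, and surjective in negative degrees in weight $0$. The associated $\infty$-category is compactly generated. Its limits and filtered colimits are computed on the complexes $B,A_1,A_2,\dots$
\end{prop}

\begin{proof}
Mixed algebras are the models of a finitary algebraic theory with several sorts. We transfer the model structure along the forgetful functor to $B,A_1,A_2,\dots$, which preserves limits and filtered colimits. It is enough to check that freely adjoining an element $y$ and its differential $\delta y$ is a weak equivalence. This operation adjoins $y$, $\delta y$, $\epsilon y$ and $\delta\epsilon y$.

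Unless $\delta y$ has weight $0$ and degree $0$, we obtain the tensor product of $A$ with the symmetric algebra of an acyclic complex. In the remaining case, $B^0$ is also replaced by the free $C^\infty$-ring $B^0\{t\}$ over it, with $t=\delta y$. Hadamard's lemma gives a split exact sequence of $B^0$-modules
\[
0\to B^0\{t\}\xrightarrow{\,t\,}B^0\{t\}\to B^0\to0,
\]
so the cohomology is again unchanged.

The forgetful functor is conservative on the $\infty$-categories, and it preserves homotopy limits and filtered homotopy colimits. The free algebras on compact complexes are therefore compact generators.
\end{proof}

It follows that the hypersheaf condition can be checked on the underlying complexes, and that equivalences of hypersheaves are detected on stalks.

\begin{prop}\label{prop: strict}
\begin{enumerate}
\item Let $\Ac$ be a sheaf of mixed algebras on $U$ whose underlying sheaf of dg $C^\infty$-rings is a smooth chart $\Bc$. Then $\Ac$ is a hypersheaf, and $\Hol(\Ac|_Z)\simeq\tau|\Ac|\big|_Z$.
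\item If $U$ is a ball, every hypersheaf of mixed algebras on $Z$ whose underlying derived smooth space is $(Z,\Bc|_Z)$ is equivalent to such a restriction $\Ac|_Z$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Each $\Ac_p$ is a complex of $C^\infty_U$-modules, so its sections compute its hypercohomology. It is acyclic outside $Z$, so $\Ac$ is equivalent to the direct image of $\Ac|_Z$. The functor $\Hol$ commutes with direct images.

(2) We represent the hypersheaf by a strict presheaf of mixed algebras \cite[Proposition 1.3.4.25]{HA}. We sheafify it and take its direct image to $U$, which gives a sheaf $(\Bc',\Ac')$ with the same stalks. The algebra $\Bc(U)$ is cofibrant, so the given equivalence is represented by a strict map $\Bc(U)\to\Bc'(U)$.

The sheaf $C^\infty_U$ is the quotient of the constant sheaf $C^\infty(U)$ by the ideal $\mathfrak z$ of locally vanishing functions, and this quotient is flat. Since $\mathfrak z^2=\mathfrak z$, the ideal $\mathfrak z\Ac'$ is stable under $\epsilon$. The action of $C^\infty(U)$ on the cohomology of $\Ac'_x$ factors through $H^0(\Bc_x)$, hence through $C^\infty_x$. By flatness, $\Ac'\to\Ac'/\mathfrak z\Ac'$ is a weak equivalence on stalks. We now have a quasi-isomorphism of sheaves $\Bc\to\Bc'/\mathfrak z\Bc'$. We define $\Ac$ by replacing the weight $0$ part of $\Ac'/\mathfrak z\Ac'$ with $\Bc_\Cb$, the action and the derivation being given by composition with this map.
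\end{proof}

\begin{thebibliography}{BMY24}

\bibitem[Ale77]{Ale77} H. Alexander. Explicit imbedding of the (punctured) disc into $\Cb^2$. \emph{Comment. Math. Helv.} 52 (1977).

\bibitem[AV65]{AV65} A. Andreotti and E. Vesentini. Carleman estimates for the Laplace--Beltrami equation on complex manifolds. \emph{Publ. Math. IHÉS} 25 (1965).

\bibitem[AJ26]{AJ26} H. Argüz and D. Joyce. B-complex manifolds with generalized corners. I. Newlander--Nirenberg theorems. arXiv:2604.22642.

\bibitem[BLX20]{BLX20} K. Behrend, H.-Y. Liao and P. Xu. Derived differentiable manifolds. arXiv:2006.01376.

\bibitem[BM18]{BM18} J. Bellier-Millès. Complex manifolds as families of homotopy algebras. \emph{Rend. Sem. Mat. Univ. Padova} 140 (2018), 129--172.

\bibitem[BMY24]{BMY24} J. Bellier-Millès and S. Yalin. André--Quillen cohomology in the context of curved algebras. arXiv:2401.14309.

\bibitem[Blo10]{Blo10} J. Block. Duality and equivalence of module categories in noncommutative geometry I. arXiv:math/0509284.

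\bibitem[Car23]{Car23} D. Carchedi. Derived manifolds as differential graded manifolds. arXiv:2303.11140.

\bibitem[CR12]{CR12} D. Carchedi and D. Roytenberg. Homological algebra for superalgebras of differentiable functions. arXiv:1212.3745.

\bibitem[DF83]{DF83} H. Donnelly and C. Fefferman. $L^2$-cohomology and index theorem for the Bergman metric. \emph{Ann. of Math.} 118 (1983).

\bibitem[Gei08]{Gei08} H. Geiges. \emph{An introduction to contact topology}. Cambridge University Press, 2008.

\bibitem[Hör90]{Hor90} L. Hörmander. \emph{An introduction to complex analysis in several variables}. Third edition, North-Holland, 1990.

\bibitem[Koh63]{Koh63} J. J. Kohn. Harmonic integrals on strongly pseudo-convex manifolds I. \emph{Ann. of Math.} 78 (1963).

\bibitem[KM58]{KM58} J.-L. Koszul and B. Malgrange. Sur certaines structures fibrées complexes. \emph{Arch. Math.} 9 (1958).

\bibitem[Lur11]{DAG} J. Lurie. Derived algebraic geometry IX: closed immersions. Preprint, 2011.

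\bibitem[Lur17]{HA} J. Lurie. \emph{Higher algebra}. 2017.

\bibitem[Mal66]{Mal66} B. Malgrange. \emph{Ideals of differentiable functions}. Oxford University Press, 1966.

\bibitem[McH89]{McH89} A. McHugh. A Newlander--Nirenberg theorem for supermanifolds. \emph{J. Math. Phys.} 30 (1989).

\bibitem[NN57]{NN57} A. Newlander and L. Nirenberg. Complex analytic coordinates in almost complex manifolds. \emph{Ann. of Math.} 65 (1957), 391--404.

\bibitem[Pal03]{Pal03} N. Pali. Faisceaux $\db$-cohérents sur les variétés complexes. arXiv:math/0305422.

\bibitem[Por15]{Por15} M. Porta. Derived complex analytic geometry I: GAGA theorems. arXiv:1506.09042.

\bibitem[Pri20]{Pri20} J. P. Pridham. A differential graded model for derived analytic geometry. \emph{Adv. Math.} 360 (2020).

\bibitem[Siu82]{Siu82} Y.-T. Siu. Complex-analyticity of harmonic maps, vanishing and Lefschetz theorems. \emph{J. Differential Geom.} 17 (1982).

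\bibitem[TV20]{TV20} B. Toën and G. Vezzosi. Algebraic foliations and derived geometry: the Riemann--Hilbert correspondence. arXiv:2001.05450.

\bibitem[Yal21]{Yal21} S. Yalin. Integrability of derived complex spaces. Abstract of a talk, Réunion annuelle du GDR de topologie algébrique, October 2021.

\bibitem[Yu12]{Yu12} S. Yu. Dolbeault dga of a formal neighborhood. arXiv:1206.5155.

\bibitem[Zen26]{Zen26} Q. Zeng. Superconnections, descent, and monodromy on transversely holomorphic foliations. arXiv:2609.04796.

\end{thebibliography}

\end{document}
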